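\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=2cm]{geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{problem*}{Problem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Hh}{\mathrm{H}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rk}{rk}

\title{On derived categories of maximally non-factorial nodal Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
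\thanks{We work over $\mathbb{C}$. Families of smooth Fano threefolds are numbered as in \cite{MM}, with the family found in the erratum numbered 4.13.}

\begin{document}

\begin{abstract}
We prove that a nodal Fano threefold has a Kawamata semiorthogonal decomposition if and only if it is maximally non-factorial.
\end{abstract}

\maketitle

Let $X$ be a Fano threefold whose singular points, if there are any, are nodes.
The analytic local class group of a node is $\mathbb{Z}$, so there is an exact sequence
$$
0\longrightarrow\Pic(X)\longrightarrow\Cl(X)\longrightarrow\mathbb{Z}^{\Sing(X)}.
$$
One calls $X$ \emph{maximally non-factorial} if $\rk\Cl(X)-\rk\Pic(X)=|\Sing(X)|$.
By \cite[Proposition~A.14]{KS2}, this happens exactly when the last arrow is surjective.
In other words, for every node $x$ there is a Weil divisor that generates the local class group at $x$ and is Cartier elsewhere.
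We say that such a divisor is \emph{simple at $x$}.

This condition arises when one tries to split the singularities off the derived category $\Db(X)$, which can be done in two ways.
A \emph{Kawamata decomposition} \cite{KPS} is an admissible semiorthogonal decomposition
$$
\Db(X)=\big\langle\mathcal{A},\Db(R_1),\ldots,\Db(R_m)\big\rangle,
$$
where $\mathcal{A}$ consists of perfect complexes and $R_1,\ldots,R_m$ are finite-dimensional algebras.
Following \cite{KS1}, an admissible subcategory \emph{absorbs the singularities} of $X$ if both its orthogonals are smooth and proper.
For nodal threefolds one wants this subcategory to be generated by \emph{$\P^{\infty,2}$-objects}, that is, by objects $Q$ such that $\Ext^\bullet(Q,Q)=\CC[\theta]$ with $\deg\theta=2$.

\begin{example*}
Suppose that $X\subset\P^4$ is the nodal quadric, and let $A\subset X$ be a plane.
Then $A$ is simple at the node, and $\O_X(-A)$ is a $\P^{\infty,2}$-object that absorbs the singularity.
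Together with $\O_X$, it generates the derived category of a finite-dimensional algebra (cf.~\cite{Kawamata2}).
\end{example*}

Let us recall what is known.
Maximal non-factoriality is necessary both for a Kawamata decomposition \cite[Theorem~1.1]{KPS} and for an absorption by $\P^{\infty,2}$-objects \cite[Proposition~6.12]{KS1}.
Kuznetsov and Shinder proved that it is sufficient for an absorption when there is only one node \cite[\S~6.3]{KS1}.
Kawamata decompositions were constructed for maximally non-factorial del Pezzo threefolds by Kawamata, Xie, Pavic and Shinder \cite{Kawamata2,Xie,PS}, and for blow ups of smooth threefolds along trees of rational curves in \cite{KPS}.
They were expected to be rare: according to \cite[Conjecture~1.3]{KPS}, the only singular nodal Fano threefolds of Picard rank one that have them are the quadric, $V_5$ and $V_{22}$.

Cheltsov, Krylov, Martinez-Garcia and Shinder raised the following question in \cite{CKMS}.

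\begin{problem*}
Does every maximally non-factorial nodal Fano threefold have a Kawamata decomposition?
\end{problem*}

As a first step, they classified such threefolds with one node and Picard rank one. The same classification was found by Kuznetsov and Prokhorov \cite{KP}.
In this paper we solve the problem, with no restriction on the Picard rank or on the number of nodes.

\begin{theorem*}
For a nodal Fano threefold $X$, the following conditions are equivalent:
\begin{enumerate}
\item $X$ is maximally non-factorial;
\item $\Db(X)$ has a Kawamata decomposition;
\item the singularities of $X$ are absorbed by a semiorthogonal collection of $\P^{\infty,2}$-objects.
\end{enumerate}
If they hold, the collection in $(3)$ can be chosen to consist of reflexive sheaves of rank one, one for each node.
\end{theorem*}

Combining this with the list in \cite{CKMS}, we get

\begin{corollary*}
For every $d\in\{2,6,8,10,12,14,16,18\}$ there is a one-nodal Fano threefold of Picard rank one, index one and degree $d$ that has a Kawamata decomposition. Thus \cite[Conjecture~1.3]{KPS} is false.
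\end{corollary*}

\begin{remark*}
By \eqref{eq:h12} below, $X$ is maximally non-factorial whenever its smoothing has $h^{1,2}=0$. So the theorem applies to all nodal degenerations of these $59$ families.
Also, by \cite[Theorems~1.5 and~1.8]{KS1}, the sheaves in $(3)$ form an exceptional collection on the total space of every smoothing of $X$ with smooth total space. Its orthogonal is a smooth and proper family of categories that extends the derived categories of the smooth fibers.
\end{remark*}

We have to show that $(1)$ implies $(2)$ and $(3)$. So, from now on, $X$ is maximally non-factorial.
We do not classify these threefolds. We reduce the theorem to the existence of a certain sequence of Weil divisors on $X$, and we construct this sequence according to the family of the smoothing $X_s$ of $X$, in the following order:
\begin{enumerate}
\item $X_s$ has Picard rank one;
\item $X_s$ is a primitive conic bundle that is not a $\P^1$-bundle;
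\item $X_s$ is a primitive $\P^1$-bundle;
\item $X_s$ is the blow up of a smooth Fano threefold along a smooth curve.
\end{enumerate}
By \cite{MM}, there are no other cases.

Let us fix notation and collect some standard facts. Set $H=-K_X$ and $d=H^3$. For a Weil divisor $D$, set $\Hh^\bullet(D)=\Hh^\bullet(X,\O_X(D))$.
Every small resolution $\widehat{X}\to X$ is projective. We write $C_x$ for its exceptional curve over a node $x$, and we use the same letter for a divisor and for its strict transform.
If $|D\cdot C_x|\leqslant 1$ for all $x$, then $\O_X(D)$ is Cohen--Macaulay, and $\Hh^\bullet(D)$ can be computed on any small resolution of any set of nodes.
A nef divisor $N$ on $\widehat{X}$ is the pullback of an ample divisor on a variety of Fano type. Hence $\Hh^{>0}(N)=0$, and $\Hh^\bullet(-N)$ is concentrated in one degree.

Put $(D,D')=H\cdot D\cdot D'$ and $\deg D=(H,D)$.
By the Lefschetz theorem and the Hodge index theorem for a general very ample surface, this form on $\Cl(X)$ has signature $(1,\rk\Cl(X)-1)$.
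Thus non-proportional classes of positive degree and non-negative square satisfy
\begin{equation}
\label{eq:hodge}\tag{$\bigstar$}
(D,D')>\sqrt{(D,D)(D',D')}.
\end{equation}

By \cite[Theorem~1.1]{JR06}, the system $|H|$ is free unless $X_s$ is in one of the families 1.1, 2.1, 10.1; the remaining threefolds listed there are not terminal.
If $|H|$ is free, its general member is a smooth K3 surface, and every effective divisor $P$ of degree $1$ is isomorphic to $\P^2$ and has $(P,P)=-2$. We call it a \emph{plane}.
A smooth surface through a node generates the local class group there. On a small resolution that does not blow up $P$, its normal bundle is $\O(-2)$.

Deformations of $X$ are unobstructed, and the nodes can be smoothed independently \cite{Friedman,Namikawa}.
So, for every $\Sigma\subset\Sing(X)$, there is a family of Fano threefolds $\mathscr{X}\to B$ over a smooth pointed curve, with central fiber $X$, that preserves the nodes in $\Sigma$ and has smooth total space at the other nodes.
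We freely replace $B$ by an \'etale neighbourhood of the marked point.
For every other fiber $X_t$ we have $\Pic(X_t)=\Pic(X)$, and $\Cl(X_t)$ is the group of classes on $X$ that are Cartier outside $\Sigma$ (cf.~\cite{JR11}).
Indeed, after a simultaneous small resolution along $\Sigma$, these groups become second cohomology groups, and the Milnor fiber of a node is $2$-connected.
This identification preserves the form $(\ ,\,)$ and the Euler characteristics of simple and Cartier divisors. A class that is effective on a general $X_t$ is effective on $X$.
For $\Sigma=\varnothing$ we get the smoothing $X_s$. For an arbitrary nodal Fano threefold we have, by \cite{Clemens},
\begin{equation}
\label{eq:h12}\tag{$\maltese$}
h^{1,2}(X_s)=h^{1,2}(\widehat{X})+|\Sing(X)|-\big(\rk\Cl(X)-\rk\Pic(X)\big).
\end{equation}

Now we describe the sequences that we are looking for.

\begin{definition*}
A sequence $(D_1,\ldots,D_n)$ in $\Cl(X)$ is \emph{semiorthogonal} if each $D_i$ is Cartier or simple, no two of them are simple at the same node, and $\Hh^\bullet(D_i-D_j)=0$ for $i<j$.
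A \emph{block} is a semiorthogonal sequence $(D_0,D_1,\ldots,D_k)$ such that $D_0$ is Cartier, the other terms are simple, and
$$
\Hh^{>0}(D_j-D_i)=0,\qquad \Hh^0(D_j-D_0)\neq 0\qquad\text{for}\ 0\leqslant i<j\leqslant k.
$$
A block is \emph{trivial} if $k=0$.
A \emph{frame} is a semiorthogonal sequence that is a concatenation of blocks and contains a simple divisor for every node of $X$.
\end{definition*}

We may add the same Cartier divisor to all terms of a frame. By Serre duality, we may also add $H$ to the first block and move it to the end.
So, if a frame has a trivial block, we may assume that it starts with the block $(0)$.

The following proposition reduces the theorem to the existence of a frame. The first half of its proof follows \cite{KS1}, and the second half uses universal extensions, as in \cite{HP14,Kawamata2}.

\begin{proposition}
\label{prop:frame}
If $X$ has a frame, then $(2)$, $(3)$ and the last assertion of the theorem hold.
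\end{proposition}

\begin{proof}
Let $D$ be simple at $x$, and let $Q=\O_X(-D)$.
Near $x$, the sheaf $Q$ is given by a $2\times 2$ matrix factorization.
Thus, for $n>0$, the sheaf $\mathcal{E}xt^n(Q,Q)$ is zero if $n$ is odd, and it is the skyscraper sheaf spanned by a power of the periodicity operator if $n$ is even.
Since $\Hh^{>0}(\O_X)=0$, we get $\Ext^\bullet(Q,Q)=\CC[\theta]$, and the object $M$ in the triangle
$$
Q[1]\longrightarrow M\longrightarrow Q\stackrel{\theta}{\longrightarrow}Q[2]
$$
is perfect. Note that $\Ext^\bullet(M,Q)=\CC$, so $\Ext^{>0}(M,M)=0$.

For $F\in\Db(X)$, the $\CC[\theta]$-module $\Ext^\bullet(Q,F)$ is finitely generated, because it is bounded below and $\Ext^\bullet(M,F)$ is finite-dimensional.
Hence $F\mapsto\RHom(Q,F)\otimes^{\mathrm{L}}_{\CC[\theta]}Q$ is right adjoint to the inclusion of $\langle Q\rangle$.
Applying this to $\O_X(D)$ and dualizing, we see that $\langle Q\rangle$ is admissible.
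For $n\gg 0$, the group $\Ext^n(Q,F)$ can be computed in the singularity category of $\widehat{\O}_{X,x}$, which is generated by $Q$. So $F$ is perfect at $x$ if $\Ext^\bullet(Q,F)=0$.

Let $(D_1,\ldots,D_n)$ be a frame. For $i\ne j$, one of $D_i$, $D_j$ is Cartier at any given point, so
$$
\Ext^\bullet\big(\O_X(-D_i),\O_X(-D_j)\big)=\Hh^\bullet(D_i-D_j).
$$
Thus the collection $\O_X(-D_n),\ldots,\O_X(-D_1)$ is semiorthogonal.
The right orthogonal to its non-invertible members consists of perfect complexes, and so does the left one by duality. Hence they are smooth and proper, which gives $(3)$.
The right orthogonal $\mathcal{A}$ to the whole collection also consists of perfect complexes, and it is admissible by \cite[\S~2.3]{KPS}.
It remains to show that the category $\mathcal{B}$ generated by one block is the derived category of a finite-dimensional algebra.

We may assume that the block is $(0,D_1,\ldots,D_k)$. Define $Q_i$ and $M_i$ as above, and set $V_i=\Hom(Q_i,\O_X)\neq 0$.
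Then $\Ext^1(M_i,\O_X)=V_i$ and $\Ext^{>1}(M_i,\O_X)=0$. Consider the universal extension
$$
M_i[-1]\longrightarrow V_i^\vee\otimes\O_X\longrightarrow N_i\longrightarrow M_i.
$$
The only possible cohomology sheaf of $N_i$ outside degree $0$ is the kernel of the evaluation map $Q_i\to V_i^\vee\otimes\O_X$.
This kernel is zero, because $Q_i$ is torsion-free of rank one. So $N_i$ is a sheaf, and it is a perfect complex.
By construction, $\Ext^{>0}(N_i,\O_X)=0$. Since $\Ext^\bullet(\O_X,M_j)=0$, we also get $\Ext^{>0}(\O_X,N_j)=0$ and
$$
\Ext^n(N_i,N_j)=\Ext^n(N_i,M_j)=\Ext^n(M_i,M_j)\quad\text{for}\ n>0.
$$
By the definition of a block, the last group vanishes unless $n=1$ and $i>j$.

Set $T_0=\O_X$, and define $T_i$ inductively as the extension of $N_i$ by copies of $T_0\oplus\cdots\oplus T_{i-1}$ given by a basis of $\Ext^1(N_i,T_0\oplus\cdots\oplus T_{i-1})$.
The long exact sequences show that $T=T_0\oplus\cdots\oplus T_k$ has $\Ext^{>0}(T,T)=0$. Since $T$ is a sheaf, it has no negative self-extensions either.

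Let $R=\mathrm{End}(T)$. As $T$ is perfect, $\RHom(T,-)$ identifies the localizing subcategory generated by $T$ with the unbounded derived category of $R$.
This subcategory contains $M_i$. It contains $Q_i$ too, because $Q_i$ is the homotopy colimit of the objects $\mathrm{Cone}(\theta^n)[-1]$.
So we get a fully faithful functor $\mathcal{B}\to\Db(R)$.
The images of the $M_i$ are perfect over $R$, so the argument given above shows that the image of $\mathcal{B}$ is right admissible.
It contains $R$, so its right orthogonal is zero. Thus $\mathcal{B}\cong\Db(R)$.
\end{proof}

To construct frames, we will compare $X$ with its deformations.
A nef divisor need not stay nef under specialization \cite{Totaro}, but this failure is always caused by planes (cf.~\cite[\S~6]{Prokhorov}).
Namely, by Kawamata's theorem \cite{Kawamata1}, the locus of a small $K$-negative extremal ray on a smooth fourfold is a disjoint union of copies of $\P^2$ with normal bundle $\O(-1)^{\oplus 2}$. The flip is obtained by blowing them up and contracting the exceptional divisors $\P^2\times\P^1$ to curves.
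If such a surface $P$ lies in a nodal fiber $\{t=0\}$ of a family over $B$, then $dt$ is a section of $\O_P(1)^{\oplus 2}$ with isolated zeros. So $P$ contains exactly one node of the fiber.

\begin{lemma}
\label{lemma:flips}
Let $\mathscr{X}\to B$ be a smoothing of $X$, and let $L$ be a divisor that is nef on the smooth fibers.
Then there are disjoint planes $P_1,\ldots,P_m\subset X$, where $m\geqslant 0$, such that each $P_j$ contains exactly one node, $(L,P_j)<0$, and their flip is a smooth fourfold $\mathscr{X}^+$, projective over $B$, with the following properties:
\begin{itemize}
\item $L$ is nef on $\mathscr{X}^+$, and $-K_{\mathscr{X}^+}$ is relatively ample for the contraction given by $L$;
\item a curve in a fiber that meets a flipped curve $\Gamma_j$ and is not $\Gamma_j$ has anticanonical degree at least $2$.
\end{itemize}
The central fiber $X^+$ is smooth along the $\Gamma_j$, and its blow up along them is the small blow up of $X$ along the $P_j$.
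\end{lemma}

\begin{proof}
Suppose that we have flipped disjoint planes $P_1,\ldots,P_k$ and obtained $\mathscr{X}_k$.
On the common blow up, with exceptional divisor $F$, the pullbacks of the canonical classes satisfy $-K_{\mathscr{X}_k}=-K_{\mathscr{X}}+F$.
So every curve in a fiber other than $\Gamma_1,\ldots,\Gamma_k$ has positive anticanonical degree, and this degree is at least $2$ if the curve meets some $\Gamma_j$ (cf.~\cite{Casagrande}).

The fourfold $\mathscr{X}_k$ is of Fano type over $B$. So its Mori cone is spanned by finitely many curves, and its nef divisors are semiample.
Since $L\cdot\Gamma_j=-(L,P_j)>0$, every extremal ray on which $L\leqslant 0$ is $K$-negative.
The locus of a ray on which $L<0$ lies in the irreducible central fiber, so this ray is small.
Its planes are covered by curves of degree $1$, so they miss the $\Gamma_j$, and we flip them.
The strict transform of $X$ meets $\P^2\times\P^1$ in the smooth divisor of bidegree $(1,1)$ given by $dt$, which implies the last assertion.
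In particular, each flip removes a node, so the process stops.
\end{proof}

We begin with the case of Picard rank one. Here, a simple divisor is called nef if it is nef on a small resolution on which it is positive on the curve over its node.

\begin{proposition}
\label{prop:rank1}
Suppose that $\Pic(X)=\mathbb{Z}h$ and $H=Ih$ with $I>0$. Then $X$ has a frame with at least $I-1$ trivial blocks.
\end{proposition}

\begin{proof}
First, suppose that $X$ has one node. By \cite{CKMS}, the extremal contractions $\pi_i\colon X_i\to Z_i$ of its two small resolutions form one of $17$ Sarkisov links, which we number as there.
Let $L_i$ be the pullback of the ample generator of $\Pic(Z_i)$, and let $k_i$ be its degree on the flopping curve of $X_i$.
Then $k_i$ is the index of $\mathbb{Z}h+\mathbb{Z}L_i$ in $\Cl(X)$, and the quotient is cyclic. So $k_i$ divides $h\cdot\ell$ for every curve $\ell$ contracted by $\pi_i$.
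This gives $k_i=1$, except for the quadric bundle in the link $\mathbf{9}$ and the $\P^1$-bundle in the link $\mathbf{12}$, where $k_i\leqslant 2$.

The divisor $k_2L_1+k_1L_2$ is Cartier, so it is a multiple of $h$.
The number $\deg L_i$ is the degree of the fiber for a del Pezzo fibration, and it is $12-\delta$ for a conic bundle with discriminant of degree $\delta$.
For a birational contraction it is $K_{Z_i}^2\cdot L_i$ minus the $L_i$-degree of the blown up curve, if there is one.
Going through the list, we find that $L_1+L_2=h$, except in the links $\mathbf{9}$ and $\mathbf{12}$. In these two links, $h=2A+L$, where $A$ is the class of the quartic or quintic del Pezzo surfaces and $L$ is the other $L_i$, so $2(h-A)=h+L$ is nef and big.
Thus, in all cases,
\begin{equation}
\label{eq:split}\tag{$\spadesuit$}
h=A+A',\qquad A\ \text{and}\ A'\ \text{are simple and nef},\qquad\deg A\leqslant\deg A'.
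\end{equation}
For $I=1$, the invariants are as follows.
\begin{center}
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|c|c|c|c|c|c|}
\hline
link & $\mathbf1$&$\mathbf2$&$\mathbf3$&$\mathbf4$&$\mathbf5$&$\mathbf6$&$\mathbf7$&$\mathbf8$&$\mathbf9$&$\mathbf{10}$&$\mathbf{11}$&$\mathbf{12}$&$\mathbf{13}$&$\mathbf{14}$&$\mathbf{15}$\\
\hline
$d$ &2&6&8&10&12&14&14&16&16&18&18&22&22&22&22\\
\hline
$\deg A$ &1&2&3&3&4&4&7&5&4&5&8&5&11&9&6\\
\hline
$(A,A)$ &0&0&0&0&0&0&2&0&0&0&2&0&4&2&0\\
\hline
\end{tabular}
\end{center}
In this table, $A'$ is big except in the links $\mathbf{1}$, $\mathbf{3}$, $\mathbf{7}$. In these three links it is the pullback of $\O(1)$ from $\P^1$ or $\P^2$, so that $\chi(-A')=0$.

Now let $X$ have nodes $x_1,\ldots,x_r$. Smoothing all nodes but $x_i$, we attach to $x_i$ a link and effective classes $A_i$, $A_i'$ that are simple at $x_i$ and satisfy $A_i+A'_i=h$.
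If $d=2$, then $r\leqslant 1$, since otherwise \eqref{eq:hodge} gives $1=(A_1,A_2)+(A_1,A'_2)\geqslant 2$.

Suppose that $N\in\{A_i,A'_i\}$ is not nef on $X$. Then $r\geqslant 2$, so $|H|$ is free.
In the family that preserves only $x_i$, take the simultaneous small resolution on which $N\cdot C_{x_i}=1$. It has an extremal ray on which $N$ is negative, and this ray is $K$-negative and small.
By Kawamata's theorem, $X$ contains a plane $P$ such that $(N,P)<0$ and $P$ passes through exactly one node $x_j\ne x_i$. Then $I=1$ and
$$
P\equiv\pm A_j+\varepsilon A_i \pmod{H},\qquad\varepsilon\in\{0,\pm 1\}.
$$
Comparing degrees modulo $d$, we see from the table that $P=A_u-A_v$, where $\{u,v\}=\{i,j\}$ and the links of $x_u,x_v$ are $\mathbf{8},\mathbf{9}$ or $\mathbf{15},\mathbf{12}$.
Since $(P,P)=-2$, we have $(A_u,A_v)=1$. Therefore
$$
(A_u,P)=-1,\qquad (A_v,P)=1,\qquad (A'_u,P)=2,\qquad (A'_v,P)=0,
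$$
and $N=A_u$. We conclude that all $A'_i$ are nef, and that every non-nef $A_i$ equals $A_v+P$, where $A_v$ is nef and $P$ is a plane with $(A_i,P)=-1$.

Set $A_0=0$ and $A'_0=h$. We claim that
\begin{equation}
\label{eq:vanishing}\tag{$\diamondsuit$}
\Hh^{>0}(A_i-A_j)=0\quad\text{for all}\ i,j\geqslant 0.
\end{equation}
We may assume that $i\ne j$. Suppose first that $A_i$ is nef. There is a small resolution on which both $A_i$ and $A'_j$ are nef, and
$$
A_i-A_j=K_X+A_i+A'_j+(I-1)h.
$$
So the Kawamata--Viehweg theorem applies, unless $I=1$ and the link of $x_j$ is $\mathbf{1}$, $\mathbf{3}$ or $\mathbf{7}$.
In these cases, $\Hh^\bullet(-A'_j)$ is concentrated in one degree and $\chi(-A'_j)=0$. So $\Hh^\bullet(-A_j)=0$ by Serre duality, and we may assume that $i\ne 0$.

The links of $x_i$ and $x_j$ cannot both be $\mathbf{7}$. Otherwise $(A_i,A_j)+(A_i,A'_j)=7$, so one of these two numbers is $3$ by \eqref{eq:hodge}. Then $A_i-A_j$ or $A_i-A'_j$ has degree $0$ and square $-2$, which contradicts the Riemann--Roch theorem on a K3 surface in $|H|$.
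Hence $(A_i,A_i)=0$ and $\deg A_i\leqslant 4$. As $\chi(A_i)=2$, the class $A_i$ is that of a smooth weak del Pezzo surface $F$ that is a fiber of a morphism to $\P^1$. Restricting to $F$, we get
$$
\Hh^\bullet(A_i-A_j)=\Hh^\bullet\big(F,K_F+A'_j\vert_F\big).
$$
By \eqref{eq:hodge}, we have $0<(A_i,A'_j)<\deg A_i\leqslant 4$. So the nef divisor $A'_j\vert_F$ is either big or the class of one fiber of a conic bundle. In both cases we get \eqref{eq:vanishing}.

If $A_i=A_v+P$ is not nef, then a suitable small resolution carries an exact sequence
$$
0\longrightarrow\O(A_v-A_j)\longrightarrow\O(A_i-A_j)\longrightarrow\O_{\P^2}(k)\longrightarrow 0,
$$
where $k=-2+(A'_j,P)\geqslant -2$. This completes the proof of \eqref{eq:vanishing}.

Order the nodes so that $\deg A_1\leqslant\cdots\leqslant\deg A_r$. Then $\Hh^0(A_i-A_j)=0$ for $i<j$.
For $0<k<I$, the class $A_i-kh=K_X+A_i+(I-k)h$ has negative degree and no higher cohomology.
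Thus $(0,A_1,\ldots,A_r),(h),\ldots,((I-1)h)$ is a frame.
\end{proof}

Therefore, we may assume that $\rk\Pic(X)\geqslant 2$.
Recall from \cite{MM} that $X_s$ is \emph{primitive} if it is not the blow up of a smooth Fano threefold along a curve.
There are $13$ such families of Picard rank at least two, and all of them are conic bundles over a surface $S$ that is $\P^2$ or $\P^1\times\P^1$.
Denote by $h$ the pullback of a line in the former case, and by $a$, $b$ the pullbacks of the two rulings in the latter case.

The orthogonal projection of a plane $P$ to $\Pic(X)\otimes\mathbb{Q}$ has square at least $(P,P)=-2$.
If $S=\P^2$, $e=\deg h$ and $k=(h,P)$, this means that
\begin{equation}
\label{eq:plane}\tag{$\dagger$}
dk^2-2ek+2\leqslant 2(e^2-2d).
\end{equation}

The primitive families without a $\P^1$-bundle structure are listed below, where $\Delta$ is the class of the discriminant curve.
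\begin{center}
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
family & 2.2 & 2.6 & 2.8 & 2.18 & 3.1 & 3.2\\
\hline
$(d,h^{1,2})$ & $(6,20)$ & $(12,9)$ & $(14,9)$ & $(24,2)$ & $(12,8)$ & $(14,3)$\\
\hline
$\Delta$ & $8h$ & $6h$ & $6h$ & $4h$ & $4a+4b$ & $2a+5b$\\
\hline
\end{tabular}
\end{center}
To treat them, we need a variant of the usual defect computation \cite{Clemens,Friedman}.

\begin{lemma}
\label{lemma:residue}
Suppose that $X$ has a single node $x$ and is a hypersurface with normal bundle $\mathcal{N}$ in a smooth fourfold $W$. Then every section of $\mathcal{N}\otimes\omega_X$ vanishes at $x$.
\end{lemma}

\begin{proof}
Let $D$ be simple at $x$. Its Chern class in $\Hh^1(X\setminus x,\Omega_X)$ gives an element of $\Hh^2_x(\Omega_X)$ that maps to zero in $\Hh^2(X,\Omega_X)$.
This element is not zero. Indeed, let $\widehat{U}$ be a small resolution of an affine neighbourhood of $x$. The class of $D$ in $\Hh^1(\widehat{U},\Omega)$ is non-zero on $C_x$, and the restriction to $\widehat{U}\setminus C_x$ is injective since $C_x$ has codimension $2$.

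The conormal sequence identifies $\Hh^2_x(\Omega_X)$ with the kernel of $\Hh^3_x(\mathcal{N}^{-1})\to\Hh^3_x(\Omega_W\vert_X)$. This kernel is the socle, because the partial derivatives of the equation of $X$ generate $\mathfrak{m}_x$.
So the socle maps to zero in $\Hh^3(X,\mathcal{N}^{-1})$. By Serre duality, this is the required assertion.
\end{proof}

\begin{lemma}
\label{lemma:six}
Suppose that $X$ has a single node $x$, and $X_s$ is in one of the six families above. Then $X$ contains a plane through $x$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{lemma:flips}, nef divisors on $X_s$ are nef on $X$, and they have the same number of sections. So we get a contraction $g\colon X\to S$ of relative Picard rank one.

Assume that $g$ maps a prime divisor $F$ to a point. Then $F$ is not Cartier. Choose $\widehat{X}$ such that $F\cdot C_x>0$.
Since $F$ is not nef over $S$, it is contracted by the second extremal contraction $\widehat{X}\to Z$ over $S$.
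As $F$ is not a plane, it follows from \cite{Mori} that either $Z$ is smooth, or $F$ is a quadric contracted to a point of type $A_1$ or $A_2$.
The divisor $-K_Z$ is ample over $S$, and its pullback $H+cF$, where $c>0$, is positive on all curves not contained in $F$. So $Z$ is a Fano threefold of the same Picard rank as $X$.

If $Z$ is singular, its smoothing \cite{Namikawa} has invariants $(d+2,h^{1,2}+1)$. This follows by comparing Euler characteristics, because $\chi(F)$ and the Milnor number of the singular point add up to $5$.
If $Z$ is smooth, then $\widehat{X}$ is its blow up at a point or along a component of a fiber of the conic bundle $Z\to S$. So $Z$ has the same $h^{1,2}$ as $X_s$, and its degree is $d+8$, $d+6$ or $d+4$.
By the tables in \cite[\S~12]{IP}, the only possibility is that $X_s$ is in the family 3.2 and $Z$ is in the family 3.3.
Then $|a|$ gives a fibration of $Z$ into cubic surfaces. But $Z$ is a divisor of degree $(1,1,2)$ in $\P^1\times\P^1\times\P^2$, and both its fibrations over $\P^1$ have degree $5$.

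Hence $g$ is flat, so $X$ is a conic bundle in the $\P^2$-bundle $\P_S(V)$, where $V=g_*\O_X(H)$.
By adjunction, $\mathcal{N}=2H+g^*\Lambda$ with $\Lambda=-K_S-\det V$. As $\Delta=2\det V+3\Lambda$, we get
$$
\mathcal{N}\otimes\omega_X=H+g^*(2K_S+\Delta).
$$
In the families 2.2, 2.6, 2.8 and 3.1, this class is $H+2h$ or $H$. In the family 2.18, it is the nef class $H-2h$ of the pencil of quadric surfaces.
All these classes are free, which contradicts Lemma~\ref{lemma:residue}.

In the family 3.2, the threefold $X_s$ is a divisor of class $2E+2a+3b$ in $\P_S(\O\oplus\O(-1,-1)^{\oplus 2})$, where $E$ is the tautological class. Thus $E=H-2a-b$ is effective on $X$, and $\deg E=2$, $(a,E)=1$.
We have $\mathcal{N}\otimes\omega_X=E+2b$, so $x\in E$ by Lemma~\ref{lemma:residue}.
Since no plane contains $x$, the surface $E$ is integral. Since $h^0(H)-h^0(H-E)=10-6=4$, the system $|H|$ maps it isomorphically onto a quadric in $\P^3$.
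This quadric is smooth, because it carries the Cartier divisor $a\vert_E$ of degree $1$. But a smooth Cartier divisor cannot pass through a node.
\end{proof}

\begin{proposition}
\label{prop:six}
If $X_s$ is in one of the six families above, then $X$ has a frame. In the family \textup{2.18}, it has a frame with a trivial block.
\end{proposition}

\begin{proof}
Let $x_1,\ldots,x_r$ be the nodes. Apply Lemma~\ref{lemma:six} to the deformation that preserves only $x_i$. Specializing, we get a plane $P_i\subset X$ that is simple at $x_i$, so it contains no other node.
Two of these planes could meet only along a curve, and $P_i$ would be both positive and negative on it. So they are disjoint.
Since $\Hh^\bullet(P_i)=\Hh^\bullet(\O_{P_i})=\CC$, the sequence $(0,P_1,\ldots,P_r)$ is a block.

In the family 2.18, we have $e=8$, so \eqref{eq:plane} gives $(h,P)\in\{0,1\}$ for every plane $P$. Hence $h$ is nef by Lemma~\ref{lemma:flips}, and $\Hh^\bullet(-h)=0$ because $\chi(-h)=0$.
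The class $H-2h$ has square $0$ and has odd degree on the lines of any plane, so it cannot be nef on a threefold that contains a plane.
Applying Lemma~\ref{lemma:flips} to the one-nodal deformations, we can therefore choose all $P_i$ such that $(H-2h,P_i)<0$. Then $(h,P_i)=1$, and $(-h),(0,P_1,\ldots,P_r)$ is a frame.
\end{proof}

The remaining primitive families are $\P^1$-bundles over $S$.

\begin{proposition}
\label{prop:bundles}
If $X_s$ is in one of the families \textup{2.32, 2.34, 2.35, 2.36, 3.27, 3.31}, then $X$ has a frame with at least $5$ trivial blocks. If $X_s$ is in the family \textup{2.24}, then $X$ has a frame.
\end{proposition}

\begin{proof}
We use the $\P^1$-bundle structure. Let $L=h$ or $L=a+b$. Then $H=2\xi+cL$ for a Cartier divisor $\xi$ and an integer $c$.
Apply Lemma~\ref{lemma:flips} to $L$. Suppose that a plane $P$ is flipped, and let $k=(L,P)<0$.
This is impossible in the families 2.32, 2.35 and 3.27, where $H$ is divisible by $2$.
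For $S=\P^2$ we have $e=12$, so \eqref{eq:plane} excludes the families 2.34 ($d=54$) and 2.36 ($d=62$), and it gives $k=-1$ in the family 2.24 ($d=30$).
In the family 3.31, we have $d=52$, $\deg a=\deg b=8$, and $c$ is odd. So $(a-b,P)$ is odd, and the projection of $P$ to $\Pic(X)\otimes\mathbb{Q}$ has square
$$
-\frac{52k^2-32k+4}{48}-\frac{(a-b,P)^2}{4}\leqslant-\frac{25}{12}<-2,
$$
which is impossible. So flips can occur only in the family 2.24.

Let $\mathscr{X}^+\to\mathscr{S}$ be the contraction given by $L$. Its fibers are curves, except for finitely many two-dimensional ones. We recall its structure.
The relatively ample divisor $\xi$ is relatively generated by \cite[Theorem~5.1]{AW93}.
Near a one-dimensional fiber, two sections of $\xi$ give a finite birational morphism to $\mathscr{S}\times\P^1$, which must be an isomorphism.
Near a two-dimensional fiber $G$, a general member of $|\xi|$ is smooth and maps to $\mathscr{S}$ by a $K$-negative birational contraction with fibers of dimension at most one. So $\mathscr{S}$ is smooth \cite[\S~4]{AW98}.
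Three sections of $\xi$ give a finite morphism onto a hypersurface $\{\sum f_iu_i=0\}\subset\mathscr{S}\times\P^2$. It is an isomorphism outside $G$, so the hypersurface is normal and the morphism is an isomorphism. Since $\mathscr{X}^+$ is smooth, the $f_i$ are local coordinates.

The central fiber of $\mathscr{S}\to B$ is smooth, because $X^+$ has isolated singularities. Its anticanonical class is a multiple of $L$, so it is isomorphic to $S$.
Moreover, the nodes of $X^+$ lie on the two-dimensional fibers $G_1,\ldots,G_q\cong\P^2$, one on each.
On a small resolution that does not blow up $G_i$, we have $\xi\vert_{G_i}=\O(1)$ and $G_i\vert_{G_i}=\O(-1)$.

Suppose that there are no flips. Let $0,F_2,\ldots,F_n$ be the pullback of a full exceptional collection of line bundles on $S$, so that $n\geqslant 3$. Since $\O_{\P^2}(-1)$ and $\O_{\P^2}(-2)$ are acyclic, and $\O_X(-\xi)$ has zero derived pushforward to $S$, the sequence
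$$
(0,G_1,\ldots,G_q),\ (F_2),\ldots,(F_n),\ (\xi),\ (\xi+F_2),\ldots,(\xi+F_n)
$$
is a frame.

In the family 2.24, we have $h\cdot\Gamma_j=1$ for every flipped curve. So $\Gamma_j$ meets $G_i$ in at most one point, and transversally.
We work on the blow up of $X^+$ along all $\Gamma_j$. Its exceptional divisors are $P_j\cong\mathbb{F}_1$, and $X$ is obtained by contracting their negative sections $C_j$.
We have $P_j\cdot C_j=-1$ and $G_i\cdot C_j=G_i\cdot\Gamma_j$. Hence the sum $G_i^+$ of $G_i$ and of all $P_j$ that meet it is a simple divisor on $X$.
The difference of any two terms of
$$
(0,P_1,\ldots,P_m,G_1^+,\ldots,G_q^+)
$$
has the form $\Theta-\Theta'$ with disjoint $\Theta$ and $\Theta'$. Each of them is zero, or some $P_j$, or the sum of some $G_i$ and several $P_j$ that meet it.
We have $\Hh^\bullet(\Theta)=\CC$. If $\Theta'\neq 0$, then $\Hh^\bullet(\O_{\Theta'})=\CC$, so $\Hh^\bullet(\Theta-\Theta')=0$. Thus our sequence is a block.
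\end{proof}

Thus, we may assume that $X_s$ is the blow up of a smooth Fano threefold $Y_s$ along a smooth irreducible curve $C_s$.
Let $\mathscr{X}\to B$ be a smoothing, let $\mathscr{E}\subset\mathscr{X}$ be the closure of the exceptional divisors of the smooth fibers, and let $E=\mathscr{E}\vert_X$.

Apply Lemma~\ref{lemma:flips} to $L=-K_{\mathscr{X}}+\mathscr{E}$. No flips occur. Indeed, a flipped curve has positive degree against both $L$ and $K_{\mathscr{X}^+}$, so it meets $\mathscr{E}$. On the other hand, $\mathscr{E}$ is covered by limits of fibers of the blow ups. These are curves of anticanonical degree $1$, because $-K_{\mathscr{X}^+}$ is ample on the fibers of the contraction given by $L$. This contradicts the lemma.

So $L$ gives a birational contraction $\mathscr{X}\to\mathscr{Y}$ with exceptional locus $\mathscr{E}$. It restricts to a birational morphism $g\colon X\to Y$, where $Y$ is a Gorenstein Fano threefold and $K_X=g^*K_Y+E$.
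Call a point $y\in Y$ \emph{special} if its fiber $F$ is two-dimensional. There are finitely many special points.
By \cite[Theorem in the Introduction, and \S~4]{AW98}, the fourfold $\mathscr{Y}$ is smooth at all other points. For a special point, $F$ is a reduced local complete intersection with ideal $\mathfrak{m}_y\O_{\mathscr{X}}$, and there are three possibilities for $F$ and its conormal bundle $\mathcal{C}$:
\begin{itemize}
\item[(A)] $F=\P^2$, $\mathcal{C}=(T_{\P^2}(-1)\oplus\O(1))/\O$, and $y$ is an ordinary double point of $\mathscr{Y}$;
\item[(B)] $F=\P^2$, $\mathcal{C}=\O^{\oplus 4}/\O(-1)^{\oplus 2}$, and $\mathscr{Y}$ is smooth at $y$;
\item[(C)] $F$ is a quadric surface, possibly singular or reducible, $\mathcal{C}$ is the restriction of the dual spinor bundle of the four-dimensional quadric, and $\mathscr{Y}$ is smooth at $y$.
\end{itemize}
In these cases, $(\det\mathcal{C},c_2(\mathcal{C}))$ is $(\O(2),2)$, $(\O(2),3)$ and $(\O(1),1)$, respectively.

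Let $\eta\colon Y'\to Y$ be the blow up of the special points, with exceptional divisors $\Pi_y$, and let $\nu\colon X'\to X$ be the blow up of their fibers. We get a morphism $g'\colon X'\to Y'$ such that $\eta\circ g'=g\circ\nu$.

\begin{lemma}
\label{lemma:structure}
The threefold $Y$ is nodal, $\nu$ is a small resolution of some nodes, and $g'$ is the blow up of a nodal curve $\Gamma$ in the smooth locus of $Y'$. Over a special point $y$, the following holds.
\begin{itemize}
\item[(A)] The point $y$ is a node of $Y$, and $\Gamma$ meets $\Pi_y\cong\P^1\times\P^1$ transversally at one point. There are two $\nu$-exceptional curves, which map to the two rulings through this point.
\item[(B)] The point $y$ is smooth, and $\Gamma$ meets $\Pi_y\cong\P^2$ transversally at three non-collinear points. There are three $\nu$-exceptional curves, which map to the lines joining these points.
\item[(C)] The point $y$ is smooth, and $\Gamma\cdot\Pi_y=2$. There is one $\nu$-exceptional curve, which maps to a line $\lambda_y\subset\Pi_y$. Either $\Gamma\cap\Pi_y$ is finite, or $\lambda_y\subset\Gamma$ and the rest of $\Gamma$ meets $\Pi_y$ transversally at three points of $\lambda_y$.
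\end{itemize}
\end{lemma}

\begin{proof}
Let $t$ be a parameter on $B$. If $g^{-1}(y)$ is not a point, then $t\notin\mathfrak{m}_{\mathscr{Y},y}^2$, since otherwise $X$ would be singular along this fiber.
So $Y$ is smooth along $g(E)$, except at the points of type (A), where $\Pi_y$ is an irreducible quadric in $\P^3$.

Let $F$ be a two-dimensional fiber. Locally, $F=\{u=v=0\}$ and $t=u\alpha+v\beta$.
The surface $F$ is a Cartier divisor on $X$ away from the zeros of the section $(\alpha,\beta)$ of $\mathcal{C}$.
Such a zero is a singular point of $X$, hence a node, so $u,v,\alpha,\beta$ are coordinates there.
Thus there are $c_2(\mathcal{C})$ zeros, $F$ is smooth at them, and $\nu$ is their small resolution.
The preimage $F'$ of $\Pi_y$ is the blow up of $F$ at these points, and $F'\to\Pi_y$ is given by sections of $\det\mathcal{C}$ that vanish at them.
Counting sections, we see that this map is given by all conics through two points in the case (A), so $\Pi_y$ is a smooth quadric. In the case (B), it is the standard quadratic transformation. In the case (C), it is the projection of $F$ from a smooth point.

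Hence the fibers of $g'$ have dimension at most one, and $g'$ maps the $\nu$-exceptional curves isomorphically to lines. In particular, $H$ is $g'$-ample. It is also relatively generated \cite[Proposition~1.3.3]{AW98}.
So, locally over $Y'$, the ideal of the divisor $K_{X'}-g'^*K_{Y'}$ is generated by two functions $f_1,f_2$ on $Y'$.
They give a finite birational morphism from $X'$ to the hypersurface $\{u_1f_2=u_2f_1\}\subset Y'\times\P^1$. This morphism is crepant by adjunction, so its conductor is trivial and it is an isomorphism.
Thus $g'$ is the blow up of the curve $\Gamma=\{f_1=f_2=0\}$.
As $X'$ has isolated singularities, we may assume that $f_1$ is a coordinate. The equation of $X'$ now shows that $\Gamma$ is nodal, and that there is exactly one node of $X'$ over each node of $\Gamma$ and none over its smooth points.

The set $\Gamma\cap\Pi_y$ is the image of the curves contracted by $F'\to\Pi_y$, and $\Gamma\cdot\Pi_y=K_{Y'}^2\cdot\Pi_y-\deg F$. This proves the lemma unless $F$ is a pair of planes.
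In that case, one plane is projected to $\lambda_y$. The other one is the blow up of $\Pi_y$ along $\Gamma\cap\Pi_y$, and it maps isomorphically to $\Pi_y$. So $\Gamma\cap\Pi_y=\lambda_y$ as schemes, which means that the other branches of $\Gamma$ are transversal to $\Pi_y$. There are three of them, since $\lambda_y\cdot\Pi_y=-1$.
\end{proof}

Let us encode this in a graph $\mathcal{G}$. Its vertices are the irreducible components $\Gamma_v$ of $\Gamma$ and the special points of type (B).
Its edges are the nodes of $\Gamma$ and, for each $y$ of type (B), the three points of $\Gamma\cap\Pi_y$, each joining $y$ to the component through it.
Every edge gives a node of $X$. For an edge of the second kind, we take the node whose exceptional curve maps to the line through the two other points.
The remaining nodes of $X$ on $E$ are two nodes for each point of type (A) and one node for each point of type (C).

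Set $E_v=g'^{-1}(\Gamma_v)$, and write $\Pi_y$ also for the pullback of $\Pi_y$ to $X'$. For a set of vertices $T$, let $\Gamma_T$ be the union of the components in $T$, and put
\begin{equation}
\label{eq:ET}\tag{$\heartsuit$}
E_T=\sum_{\Gamma_v\in T}E_v+\sum_y k_y(T)\Pi_y,\qquad
k_y(T)=\begin{cases}\Gamma_T\cdot\Pi_y-1&\text{if}\ y\in T,\\ \Gamma_T\cdot\Pi_y&\text{otherwise}.\end{cases}
\end{equation}
If $T$ is the set of all vertices, then $E_T=E$.

\begin{lemma}
\label{lemma:tree}
The divisor $E_T$ generates the local class group at the nodes given by the edges with exactly one end in $T$, and it is Cartier at all other points of $X$. The graph $\mathcal{G}$ is a tree, and $Y$ is maximally non-factorial.
\end{lemma}

\begin{proof}
Over the nodes of $\Gamma$, the first assertion follows from the equation of $X'$.
Let $C$ be a $\nu$-exceptional curve that maps to a line $\lambda\subset\Pi_y$. Then $\Pi_y\cdot C=-1$, and $E_v\cdot C$ is the length of $\Gamma_v\cap\lambda$ whenever $\Gamma_v\neq\lambda$.
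This gives the assertion in the cases (A) and (B).
In the case (C), we need $E_v\cdot C=\Gamma_v\cdot\Pi_y$ for all $v$. The sum of these equalities holds, because $E\cdot C=0$.
If $\Gamma\cap\Pi_y$ is finite, then $E_v\cdot C\leqslant\Gamma_v\cdot\Pi_y$ for all $v$, so we are done. Otherwise, the equality holds for all $\Gamma_v\ne\lambda$ by transversality, and hence also for $\lambda$.

The connected components of $\mathcal{G}$ therefore give $g$-exceptional Cartier divisors that are linearly independent modulo $\Pic(Y)$. Since $Y_s$ is a smoothing of $Y$, we have $\rk\Pic(X)=\rk\Pic(Y)+1$, so $\mathcal{G}$ is connected.
Suppose that it has $n_0$ vertices and $n_1$ edges, and that there are $n$ points of the types (A) and (C). Then
$$
\rk\Cl(X)=\rk\Cl(Y)+n_0+n,\qquad |\Sing(X)|=|\Sing(Y)|+n_1+n.
$$
As $X$ is maximally non-factorial, we get
$$
\big(|\Sing(Y)|-\rk\Cl(Y)+\rk\Pic(Y)\big)+(n_1-n_0+1)=0.
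$$
Both summands are non-negative, so both vanish.
\end{proof}

In particular, all $\Gamma_v$ are smooth. By \eqref{eq:h12}, the sum of their genera is the genus of $C_s$.
Removing an edge splits $\mathcal{G}$ into two subtrees, which we call its \emph{sides}.
Call a side \emph{heavy} if it contains an irrational component of $\Gamma$, or if it contains all components that meet $\Pi_y$ for some $y$ of type (C).

\begin{lemma}
\label{lemma:root}
There is a vertex of $\mathcal{G}$ that lies in all heavy sides.
\end{lemma}

\begin{proof}
It is enough to show that the two sides of an edge are never both heavy. Indeed, we then take a minimal heavy side, if there is one, and choose its vertex adjacent to the removed edge.

If $X_s$ is in the family 2.1 or 10.1, then $C_s$ has genus at most $1$ and $\deg E\leqslant 4$. By \eqref{eq:ET}, a point of type (C) forces $\deg E>4$, so the assertion holds.
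In the other cases, a general $S\in|H|$ is a smooth K3 surface that meets each $g$-exceptional prime divisor in an integral curve. For $v\ne w$, we have
$$
(E_v,E_v)=2g(\Gamma_v)-2,\quad (E_v,E_w)=|\Gamma_v\cap\Gamma_w|,\quad (E_v,\Pi_y)=\Gamma_v\cdot\Pi_y,\quad(\Pi_y,\Pi_y)=-2.
$$
To a heavy side we attach an effective divisor $N$. If the side contains an irrational $\Gamma_v$, let $N=E_v$. Otherwise, let $y$ be as in the definition of a heavy side.
\begin{itemize}
\item If $\Gamma\cap\Pi_y$ is finite, take the path in $\mathcal{G}$ between the two (possibly equal) components that meet $\Pi_y$. Let $N$ be the sum of $\Pi_y$ and of the divisors $E_v$ or $\Pi_{y'}$ corresponding to its vertices.
\item If $\lambda_y\subset\Gamma$, let $N$ be the sum of $\Pi_y$ and of the divisors $E_v$ for $\lambda_y$ and its three neighbours.
\end{itemize}
In these two cases, $N$ is orthogonal to all its components. So $N\vert_S$ is either an integral curve of positive arithmetic genus, or a nef divisor of square zero.
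By \cite{SaintDonat}, it is free, and its general member is a disjoint union of smooth curves of positive genus.

Suppose that both sides of an edge are heavy, and let $N$ and $N'$ be the attached divisors. Only this edge can contribute to $(N,N')$, so $(N,N')\leqslant 1$.
The classes $N$ and $N'$ are not proportional, since exceptional prime divisors are linearly independent. So $(N,N')=1$ by \eqref{eq:hodge}.
We get a free linear system of degree $1$ on a curve of positive genus, which is absurd.
\end{proof}

Fix such a vertex. For every edge, call the side that does not contain it a \emph{tail}. Any two tails are nested or disjoint, and no tail is heavy.
Let $T_1,\ldots,T_p$ be the tails, ordered by increasing number of vertices, and let $y_1,\ldots,y_q$ be the points of type (C).

\begin{lemma}
\label{lemma:block}
The sequence $(0,\Pi_{y_1},\ldots,\Pi_{y_q},E_{T_1},\ldots,E_{T_p})$ is a block on $X$. If $C_s$ is rational and $-K_{Y_s}\cdot C_s\leqslant 2$, it stays semiorthogonal when $E$ is appended.
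\end{lemma}

\begin{proof}
By Lemmas~\ref{lemma:structure} and \ref{lemma:tree}, the non-zero terms are simple at distinct nodes.
Under the extra assumption, all $\Gamma_v$ are rational and $\deg E\leqslant 4$, so there are no points of type (C). In this case we treat the whole tree as one more tail.

Let $D$ be the difference of two distinct terms. After cancellation, we have
$$
D=g'^{-1}(\Gamma_{U'})-g'^{-1}(\Gamma_U)-\sum_y k_y\Pi_y,
$$
where each of $U$, $U'$ is empty, or a tail, or the difference of two nested tails. So $U$ is connected. The curves $\Gamma_U$ and $\Gamma_{U'}$ are disjoint, since no edge joins two disjoint tails.
Over a subcurve of $\Gamma$, the morphism $g'$ is a $\P^1$-bundle, and the exceptional divisor of $g'$ has degree $-1$ on its fibers. Hence
$$
Rg'_*\O_{X'}(D)=\mathcal{I}_{\Gamma_U}\Big(-\sum k_y\Pi_y\Big).
$$
Let $Z$ be the reduced union of $\eta(\Gamma_U)$ and of the points $y$ with $k_y>0$. We claim that $Rg_*\O_X(D)=\mathcal{I}_Z$.

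This has to be checked near a special point $y$. Let $k=k_y$, and let $j$ be the number of branches of $\Gamma_U$ that meet $\Pi_y$ and do not lie in it.
The vertices $y$ of type (B) and $\lambda_y\subset\Gamma$ are trivalent. If such a vertex lies in $U$, then so does at least one of its neighbours. If it does not, then at most one of them lies in $U$.
Since tails are not heavy, we see from \eqref{eq:ET} that the $j$ branches are transversal to $\Pi_y$, and that one of the following cases holds:
\begin{itemize}
\item $\Gamma_U\cap\Pi_y=\varnothing$ and $-2\leqslant k\leqslant 1$, where $k\geqslant -1$ for the type (A), and $k=1$ only if the subtracted term is $\Pi_y$ itself;
\item $j=1$, $k\in\{0,1\}$, and no component of $\Gamma_U$ lies in $\Pi_y$;
\item $y$ has type (B), and $(j,k)$ is $(2,1)$ or $(3,2)$;
\item $y$ has type (C), $\lambda_y\subset\Gamma_U$, and $(j,k)$ is $(1,0)$, $(2,0)$ or $(2,1)$.
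\end{itemize}
In all cases $R\eta_*\O_{Y'}(-k\Pi_y)=\mathfrak{m}_y^{\max(k,0)}$, which settles the first case.
In the other cases, $Z$ consists near $y$ of $j$ smooth branches with independent tangent directions, so $\mathcal{I}_Z\subset\mathfrak{m}_y^k$. Moreover,
$$
R\eta_*\O_{\Gamma_U}(-k\Pi_y)=\mathfrak{m}_y^k\O_Z.
$$
Indeed, for $k>0$ both sides are the direct sum of the $k$-th powers of the maximal ideals of the branches; in the last case, we use that a section of $\O_{\lambda_y}(1)$ is freely determined by its values at two points. For $k=0$, both sides are $\O_Z$.
The claim now follows from the ideal sequence of $\Gamma_U$.

The scheme $Z$ is empty, or a point, or a connected union of smooth rational curves that meet with independent tangent directions and form no cycles.
Hence $\Hh^\bullet(D)=\CC$ if $Z=\varnothing$, and $\Hh^\bullet(D)=0$ otherwise.
If we subtract a later term from an earlier one, then $Z\neq\varnothing$. If we subtract $0$, then $Z=\varnothing$. This proves the lemma.
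\end{proof}

Now we can lift frames from $Y$ to $X$. This is modelled on the augmentation of exceptional sequences of line bundles on surfaces \cite{HP11}.

\begin{proposition}
\label{prop:blowup}
Suppose that $Y$ has a frame with $n\geqslant 1$ trivial blocks. Then $X$ has a frame with at least $n-1$ trivial blocks. If $C_s$ is rational and $-K_{Y_s}\cdot C_s\leqslant 2$, then $X$ has a frame with at least $n$ trivial blocks.
\end{proposition}

\begin{proof}
We may assume that the frame on $Y$ starts with the block $(0)$. Replace this block by the block from Lemma~\ref{lemma:block}, followed by $(E)$ under the extra assumption. Let $D$ be any other term of the frame.
If $D$ is not simple at a point of type (A), then it is Cartier along $g(E)$, and we replace it by $g^*D$.

Suppose that $D$ is simple at a point $y$ of type (A). With a suitable order of the rulings, there is a divisor $D'$ on $Y'$ that equals $\eta^*D$ away from $\Pi_y$ and has bidegree $(1,0)$ on $\Pi_y$. Then $D'+\Pi_y$ has bidegree $(0,-1)$.
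We replace $D$ by the two consecutive terms $g'^*D'$ and $g'^*D'+\Pi_y$. By Lemma~\ref{lemma:structure}, they are simple at the two nodes over $y$, one at each.
Note that $\Hh^\bullet(-\Pi_y)=\Hh^\bullet(Y,\mathfrak{m}_y)=0$ and $\Hh^\bullet(\Pi_y)=\CC$.

The new sequence contains exactly one simple divisor for each node of $X$. To compute the remaining cohomology groups, we push forward by $g'$, as in the proof of Lemma~\ref{lemma:block}, and then by $\eta$.
Near a smooth special point, adding $k\Pi_y$ with $0\leqslant k\leqslant 2$ to a pullback does not change its derived pushforward.
Near a node, the derived pushforward of a line bundle is a reflexive sheaf if its bidegree on $\Pi_y$ is, up to order, one of
$$
(0,0),\quad(-1,-1),\quad(1,0),\quad(0,-1),\quad(-1,-2).
$$
These are the only bidegrees that occur.
So the difference of lifts of two distinct terms has the same cohomology as the difference of these terms on $Y$.
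Likewise, if $N$ is one of the terms that replace $(0)$, and $\widetilde{D}$ is a lift of $D$, then $\Hh^\bullet(N-\widetilde{D})=\Hh^\bullet(Y,\O_Y(-D))=0$.
Thus we have obtained a frame.
\end{proof}

It remains to put the pieces together. The table at the end of the paper gives a blow down $X_s\to Y_s$ for each imprimitive family, following \cite{MM}.
Its second column is a lower bound for the number of trivial blocks in a suitable frame on any maximally non-factorial nodal Fano threefold with smoothing $Y_s$.
If $Y_s$ has Picard rank one or is primitive, this bound comes from Propositions~\ref{prop:rank1}, \ref{prop:six} and \ref{prop:bundles}.
Otherwise, it follows from an earlier row by Lemma~\ref{lemma:tree} and Proposition~\ref{prop:blowup}.
All these bounds are positive, so Proposition~\ref{prop:blowup} applies in every row.
Hence every maximally non-factorial nodal Fano threefold has a frame. By Proposition~\ref{prop:frame}, this proves the theorem.

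\medskip

We finish by writing down the algebra in the simplest new cases.

\begin{example*}
Let $X$ be any of the $17$ types of threefolds classified in \cite{CKMS}, let $A$ be as in \eqref{eq:split}, and let $V=\Hh^0(A)$ and $n=\dim V$.
For the block $(0,A)$, the proof of Proposition~\ref{prop:frame} gives $T=\O_X\oplus N$, where $N$ fits into an exact sequence
$$
0\longrightarrow\O_X(-A)\longrightarrow V^\vee\otimes\O_X\longrightarrow N\longrightarrow\O_X(-A)\longrightarrow 0.
$$
We have $\Hom(\O_X,N)=V^\vee$, $\Hom(N,\O_X)=V$ and $\mathrm{End}(N)=\CC\oplus(V^\vee\otimes V)/\CC$.
So $\Db(X)=\langle\mathcal{A},\Db(R)\rangle$, where $R$ is the path algebra of the quiver with two vertices, arrows $\alpha_1,\ldots,\alpha_n$ in one direction and $\beta_1,\ldots,\beta_n$ in the other, modulo the relations
$$
\beta_i\alpha_j=0\ \text{for all}\ i,j,\qquad\alpha_1\beta_1+\cdots+\alpha_n\beta_n=0.
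$$
Its dimension is $(n+1)^2$. For instance, the threefolds with the link $\mathbf{6}$ are birational to smooth cubic threefolds, and their singularity is carried by an algebra of dimension $9$.
\end{example*}

\newpage

\begin{center}
Table of the blow downs $X_s\to Y_s$ used in the proof.

\medskip

\renewcommand\arraystretch{1.4}
\begin{tabular}{|c|c|l|}
\hline
$Y_s$ & Trivial blocks & $X_s$\\
\hline
\hline
$\P^3$ & 3 & 2.4, 2.9, 2.12, 2.15, 2.17, 2.19, 2.22, 2.25, 2.27, 2.28, 2.30, 2.33\\
\hline
quadric & 2 & 2.7, 2.13, 2.21, 2.23, 2.26, 2.29, 2.31\\
\hline
$V_1,\ldots,V_5$ & 1 & 2.1, 2.3, 2.5, 2.10, 2.11, 2.14, 2.16, 2.20\\
\hline
2.18 & 1 & 3.4\\
\hline
2.29 & 1 & 3.10, 3.15\\
\hline
2.31 & 1 & 3.20\\
\hline
2.32 & 5 & 3.7, 3.13, 3.24\\
\hline
2.33 & 2 & 3.6, 3.12, 3.18, 3.25\\
\hline
2.34 & 5 & 3.3, 3.5, 3.8, 3.17, 3.21, 3.22, 3.28\\
\hline
2.35 & 5 & 3.11, 3.14, 3.16, 3.19, 3.23, 3.26, 3.29, 3.30\\
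\hline
2.36 & 5 & 3.9\\
\hline
3.19 & 4 & 4.4\\
\hline
3.24 & 4 & 4.7\\
\hline
3.25 & 1 & 4.6\\
\hline
3.27 & 5 & 4.1, 4.3, 4.8, 4.13\\
\hline
3.28 & 4 & 4.5, 4.10, 4.11\\
\hline
3.30 & 4 & 4.9, 4.12\\
\hline
4.4 & 3 & 5.1\\
\hline
4.9 & 3 & 5.2\\
\hline
$\P^1\times S_{k+1}$ & 3 & $\P^1\times S_k$, for $k=6,5,\ldots,1$\\
\hline
\end{tabular}
\end{center}

\medskip
\noindent
Here $V_k$ is a del Pezzo threefold of degree $k$, and $S_k$ is a del Pezzo surface of degree $k$, so that $\P^1\times S_7$ is the family 4.10. In the last row, the center of the blow up is a rational curve of anticanonical degree $2$.

\end{document}
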